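\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[total={15.9cm,22.9cm},centering]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\dfk}{\mathfrak{d}}
\newcommand{\cfk}{\mathfrak{c}}
\newcommand{\pfk}{\mathfrak{p}}
\newcommand{\Zfk}{\mathfrak{Z}}
\newcommand{\oM}{\overline{M}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\ho}{\widehat{\omega}}
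\newcommand{\an}{\mathrm{an}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Heights of Drinfeld modular varieties]{Kronecker terms at negative integers and heights of Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the arithmetic self-intersection number of the Hodge bundle, equipped with Taguchi's metric, on the Drinfeld modular variety of any rank $r$ over any global function field. Up to an explicit term at infinity, it is given by the derivative of $\zeta_A(s)\zeta_A(s-1)\cdots\zeta_A(s-r+1)$ at $s=0$. More generally, all mixed intersection numbers of Hecke translates of the Hodge bundle, at arbitrary level, are given by derivatives of Godement--Jacquet integrals. We deduce a Colmez-type formula for every special subvariety of a Drinfeld modular variety, and show that only finitely many special subvarieties have bounded height. The proof averages the Kronecker limit formula on the Berkovich period domain against the Monge--Amp\`ere measures of the successive minima of the period lattice.
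\end{abstract}

\maketitle

\section{Introduction}

Over $\QQ$, logarithmic derivatives of zeta functions at non-positive integers measure heights. Give the Hodge bundle $\omega$ on the moduli stack of elliptic curves the metric $\Vert\alpha\Vert^2=|\int\alpha\wedge\bar\alpha|$. Kronecker's limit formula expresses the norm of the discriminant through the derivative of an Eisenstein series at $s=0$. Summing it over the elliptic curves with complex multiplication by the integers of a field $K$, one obtains their height in terms of $\zeta_K'(0)/\zeta_K(0)$.

One dimension higher, Bost and K\"uhn (see \cite{Kuh}) computed the height of the modular curve itself. In the above normalization their formula is
\[
\frac{\ho^{\,2}}{\deg\omega}=-\frac{\zeta'(0)}{\zeta(0)}-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12 .
\]
A similar formula is expected for every Shimura variety (cf.\ \cite{MR}). It has been established for several orthogonal and unitary families, under restrictions on the level \cite{BBK,Hor,BH,Guo}.

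Over global function fields, Wei proved the limit formula in every rank and computed the heights of CM Drinfeld modules \cite{Wei20}. In \cite{Wei25} he extended the formula to the Berkovich period domain, and interpreted the ``Kronecker term'' at $s=0$ of an arbitrary extension as an average of logarithms of covolumes of period lattices. The purpose of this paper is to pass from $s=0$ to the negative integers, and from points to Drinfeld modular varieties of arbitrary rank and level.

\subsection{Preliminaries on the Hodge bundle}\label{sec:prelim}

Let $k$ be the function field of a smooth projective geometrically connected curve $C$ of genus $g$ over $\FF_q$. Fix a closed point $\infty$ of degree $d$, and put
\[
A:=\Gamma(C-\{\infty\},\Ocal_C),\qquad Q:=q^d,\qquad \ell:=\ln Q,\qquad \zeta_A(s):=\sum_{0\ne\mathfrak a\subset A}\#(A/\mathfrak a)^{-s}.
\]
We use the standard notation $O_\infty\subset k_\infty\subset\CC_\infty$, and a uniformizer $\pi$ at $\infty$ has $|\pi|=Q^{-1}$. Let $\AA^\infty$ be the ring of finite adeles and $\hA$ its maximal compact subring.

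Let $M_r$ be the coarse moduli scheme over $A$ of Drinfeld $A$-modules of rank $r$. Adding the modules of smaller rank gives a projective $A$-scheme $\oM_r$, on which the Hodge bundle $\omega$ is an ample $\QQ$-line bundle (Section~\ref{sec:comp}). This model defines metrics on $\omega$ at the finite places. At $\infty$, Drinfeld's uniformization \cite{Dri} reads
\[
M_{r,\CC_\infty}^{\an}=\coprod_{[\Pi]}\GL(\Pi)\backslash\Omega^r ,
\]
where $\Omega^r$ is the Berkovich period domain and $\Pi\subset k^r$ runs through the classes of projective $A$-modules of rank $r$. A point $z\in\Omega^r$ gives a period lattice $\Lambda\cong\Pi$ of \emph{covolume} $D(\Lambda)=\Vert\Pi\Vert_A\cdot\im(z)$ (see \cite[\S4.2]{Wei25}, or Section~\ref{sec:approx} below). The \emph{Taguchi metric} \cite{Tag} assigns the norm $|F(\Lambda)|\,D(\Lambda)^{w/r}$ to a modular form $F$ of weight $w$.

We write $\ho$ for $\omega$ with these metrics. Its height function on $M_r(\bar k)$ is the stable Taguchi height. As in the classical case, the metric is singular along the boundary. We shall see that it is a decreasing limit of semipositive model metrics. Intersection numbers are defined by passing to this limit, and do not depend on the approximation (Section~\ref{sec:int}). A priori they may equal $-\infty$.

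On the tower of moduli schemes with level structure, a compact open subgroup $Y\subset(\AA^\infty)^r$ determines a metrized line bundle $\ho_Y$ with generic fiber $\omega$ (Section~\ref{sec:radii}). When $Y$ is an $\hA$-lattice, $\ho_Y$ is the metrized Hodge bundle of the isogenous Drinfeld module with Tate module $Y$. In particular $\ho_{\hA^r}=\ho$.

\subsection{Main theorem}

Normalize the Haar measures so that $\hA^r$ and $\GL_r(\hA)$ have volume one. Given compact open subgroups $Y_1,\dots,Y_r$ of $(\AA^\infty)^r$, set
\[
Z(s;Y_1,\dots,Y_r):=\prod_{i=1}^r\vol(Y_i)^{-s/r}\int_{\GL_r(\AA^\infty)}\one_{Y_1}(x_1)\cdots\one_{Y_r}(x_r)\,|\det x|^s\,d^\times x ,
\]
where $x_1,\dots,x_r$ are the columns of $x$. The integral converges for $\re(s)>r$ and is a rational function of $q^{-s}$. When every $Y_i$ is $\hA^r$, it equals
\[
Z_r(s):=\zeta_A(s)\,\zeta_A(s-1)\cdots\zeta_A(s-r+1).
\]
Finally, put
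\[
\sigma_r(Q):=\frac{\ln Q}{2}\sum_{m=1}^{r-1}\binom rm\Big(\frac mr\Big)^m\Big(1-\frac mr\Big)^{r-m}\,\frac{Q^m+1}{Q^m-1}.
\]

\begin{thm}\label{thm:main}
Let $r\ge1$. For all compact open subgroups $Y_1,\dots,Y_r$ of $(\AA^\infty)^r$, the arithmetic intersection number $\ho_{Y_1}\cdots\ho_{Y_r}$ is finite, and
\[
\frac{\ho_{Y_1}\cdots\ho_{Y_r}}{\deg(\omega^{r-1})}=-\frac{Z'(0;Y_1,\dots,Y_r)}{Z(0;Y_1,\dots,Y_r)}-\sigma_r(Q).
\]
Here the numerator and the denominator on the left are computed at any one level where all $\ho_{Y_i}$ are defined. In particular,
\begin{equation}\label{eqn:volume}
\frac{\ho^{\,r}}{\deg(\omega^{r-1})}=-\sum_{i=0}^{r-1}\frac{\zeta_A'(-i)}{\zeta_A(-i)}-\sigma_r(Q).
\end{equation}
\end{thm}

\begin{rem}
(1) On the moduli stack, $\deg(\omega^{r-1})=(-1)^rZ_r(0)$ (see Proposition~\ref{prop:average}). So the value of $Z_r$ at $s=0$ gives the geometric volume, and its derivative gives the arithmetic volume.

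(2) For $r=2$ the right side of \eqref{eqn:volume} is
\[
-\frac{\zeta_A'(0)}{\zeta_A(0)}-\frac{\zeta_A'(-1)}{\zeta_A(-1)}-\frac{(Q+1)\ln Q}{4(Q-1)}.
\]
As $Q\to1$, the last term tends to the constant $-1/2$ of Bost and K\"uhn.

(3) Hecke correspondences are a special case. Let $Y\subset\hA^r$ be a sublattice with quotient $A/\pfk$, where $\pfk$ is a prime of norm $q_\pfk$. For $0\le j\le r$ the theorem gives
\[
\frac{\ho^{\,r-j}\cdot\ho_Y^{\,j}-\ho^{\,r}}{\deg(\omega^{r-1})}=\Big(\frac{r-j}{r}-\frac{q_\pfk^{r-j}-1}{q_\pfk^r-1}\Big)\ln q_\pfk .
\]
Indeed, the integral is $Z_r(s)\big(q_\pfk^{-s}+(1-q_\pfk^{-s})(q_\pfk^{r-j}-1)/(q_\pfk^r-1)\big)$, as one sees by reducing one row of $x$ modulo $\pfk$. For $r=2$, compare Autissier's formula \cite{Aut}.
\end{rem}

\subsubsection*{Earlier work over function fields}
The case $r=1$ is essentially Wei's Colmez-type formula \cite{Wei20}. In higher dimension, the closest work is that of Feng--Yun--Zhang \cite{FYZ}, extended in \cite{WW}. They define a regularized arithmetic volume of moduli stacks of shtukas, as a trace on the cohomology of $\mathrm{Bun}_G$, and express it by derivatives of products of zeta values. Their results cover general reductive group schemes over $C$ and any number of legs. They do not involve a metric at a distinguished place, the boundary of a compactification, or level structures. Theorem~\ref{thm:main} concerns the actual heights for Taguchi's metric. To our knowledge it is new for every $r\ge2$.

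\subsection{Strategy of the proof}

The discriminant vanishes on $\oM_r$ exactly along $\oM_{r-1}$, which suggests an induction on $r$. For the Taguchi metric, however, the height of the boundary and the integral of the logarithm of the norm of the discriminant are both infinite. We therefore work with the metric
\[
x_N(\Lambda):=-\ln\big(\text{the $N$-th successive minimum of the $\FF_q$-vector space }\Lambda\big).
\]
It is a model metric on all of $\oM_r$, and it restricts to the same metric on $\oM_{r-1}$. The proof has four steps.

\begin{itemize}
\item[(i)] The Monge--Amp\`ere measure of $x_N$ is an explicit signed measure on the set of vector bundles of rank $r$ on $C$ (Proposition~\ref{prop:MA}).
\item[(ii)] We integrate the Kronecker limit formula against this measure. As $N\to\infty$, Siegel's mass formula produces the logarithmic derivative of the zeta function at $1-r$ (Proposition~\ref{prop:average}).
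\item[(iii)] The $x_N$ satisfy quadratic relations in the intersection ring. These determine the effect of replacing $x_N$ by the Taguchi metric, and they account for $\sigma_r(Q)$ (Section~\ref{sec:level1}).
\item[(iv)] The intersection numbers at all levels form a distribution on $\Mat_r(\AA^\infty)$. Its transformation law under $\GL_r(\AA^\infty)$ determines it from the single number \eqref{eqn:volume} (Section~\ref{sec:level}).
\end{itemize}

\subsection{Application to special subvarieties}\label{sec:app-intro}

Let $K/k$ be an extension of degree $n$ with only one place above $\infty$; it need not be separable. Let $Q_K$ be the norm of that place, $\Ocal_K$ the integral closure of $A$ in $K$, $g_K$ the genus of $K$, and $q_K$ the number of its constants. Put
\begin{equation}\label{eqn:disc}
\dfk_K:=q_K^{2g_K-2}\,Q_K\big/\big(q^{2g-2}\,Q\big)^n .
\end{equation}
This is the quantity $\dfk(\Ocal_K/A)$ of \cite{Wei25}. It is the norm of the discriminant of $\Ocal_K/A$ when $\infty$ is tamely ramified.

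Let $Y\subset(\AA_K^\infty)^r$ be an $\hA$-lattice, not necessarily stable under $\Ocal_K$. A Drinfeld $\Ocal_K$-module of rank $r$ with full level structure is isogenous to a Drinfeld $A$-module of rank $nr$ with Tate module $Y$. These $A$-modules sweep out an irreducible subvariety $\Zfk(K,Y)$ of $M_{nr,k}$ of dimension $r-1$. The geometric components of the varieties $\Zfk(K,Y)$ are the \emph{special subvarieties} (see \cite{Hub}). The height of $\Zfk=\Zfk(K,Y)$, and of each of its components, is
\[
h(\Zfk):=\frac{\ho^{\,r}\cdot\overline\Zfk}{r\,\deg(\omega^{r-1}\cdot\overline\Zfk)} .
\]
Let $\zeta_Y(s)$ be the function $Z(s;Y,\dots,Y)$ formed with $\Ocal_K$ in place of $A$, and put $\widetilde\zeta_Y(s):=\dfk_K^{rs/2}\zeta_Y(s)$.

\begin{thm}\label{thm:special}
For all $K$, $r$ and $Y$ as above,
\[
h\big(\Zfk(K,Y)\big)=-\frac1{nr}\left(\frac{\widetilde\zeta_Y'(0)}{\widetilde\zeta_Y(0)}+\sigma_r(Q_K)\right).
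\]
\end{thm}

For $r=1$ this is the formula of \cite{Wei20} for CM points. Let $\cfk(Y)$ be the index in $Y$ of its largest $\widehat\Ocal_K$-submodule.

\begin{cor}\label{cor:northcott}
With an implied constant depending only on $A$ and $nr$,
\[
h\big(\Zfk(K,Y)\big)=\frac{\ln\dfk_K}{2n}+\frac{\ln\cfk(Y)}{nr}+O\Big(\ln(g_K+2)+\ln\ln\big(3\cfk(Y)\big)\Big).
\]
Hence, for fixed $A$ and fixed rank $nr$, only finitely many special subvarieties have height below a given bound.
\end{cor}

\subsection{Contents}

Section~\ref{sec:metrics} introduces the metrics and their intersection numbers. In Section~\ref{sec:MA} we determine the Monge--Amp\`ere measure of $x_N$, and in Section~\ref{sec:average} we average the limit formula against it. Formula \eqref{eqn:volume} is proved in Section~\ref{sec:level1}, and Theorem~\ref{thm:main} in Section~\ref{sec:level}. Section~\ref{sec:special} treats special subvarieties.

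\section{Metrics on the Hodge bundle}\label{sec:metrics}

In this section we fix the compactification, recall the intersection theory that we need, and approximate the Taguchi metric.

\subsection{The compactified moduli scheme}\label{sec:comp}

Put $\deg a:=\log_q\#(A/aA)$. The $\FF_q$-algebra homomorphisms $\varphi:A\to R\{\tau\}$ of the form
\[
\varphi_a=a+\sum_{i=1}^{r\deg a}g_i(a)\tau^i ,
\]
with $R$ an $A$-algebra, are parametrized by an affine $A$-scheme of finite type. Let $S_r$ be its reduced coordinate ring, graded by giving $g_i(a)$ the weight $q^i-1$. Set $\oM_r:=\Proj S_r$ and $\omega:=\Ocal(1)$. The geometric points of $\oM_r$ are the isomorphism classes of Drinfeld modules of ranks $1,\dots,r$, and $\oM_{r-1}$ is closed in $\oM_r$.

Fix a non-constant $a_0\in A$, and put $\Delta:=g_{r\deg a_0}(a_0)$. It has weight $w_0:=|a_0|^r-1$, and $M_r$ is the affine open set $\{\Delta\ne0\}$. The moduli stack of Drinfeld modules of rank $r$ is smooth over $A$ of relative dimension $r-1$, and its generic fiber is irreducible over $k$ at every level \cite{Dri} (see also \cite[\S1]{Pin}). So $M_r$ is integral of dimension $r$ and flat over $A$.

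\begin{lem}\label{lem:div}
The scheme $\oM_r$ is integral. For $r\ge2$, the divisor of $\Delta$ on $\oM_r$ is a positive multiple of $\oM_{r-1}$.
\end{lem}

\begin{proof}
We have $\oM_1=M_1$. Let $r\ge2$, and let $W$ be the closure of $M_r$. The zero set of $\Delta$ on $W$ is non-empty, because $\omega$ is ample, and it has pure dimension $r-1$. It lies in $\oM_{r-1}$, which by induction is irreducible of that dimension. So it equals $\oM_{r-1}$, and $W=\oM_r$.
\end{proof}

\subsection{Intersection numbers}\label{sec:int}

Analytic spaces are taken over $\CC_\infty$. A point of $\oM_r^{\an}$ is represented by an $A$-lattice $\Lambda\ne0$ of rank at most $r$ in a complete algebraically closed extension of $\CC_\infty$. We write metrics additively. A \emph{metric of weight $w$} is a function with $f(c\Lambda)=f(\Lambda)-w\ln|c|$, and it gives a section $F$ of $\omega^w$ the norm $|F|e^{-f}$. It is completed by the model $(\oM_r,\omega^w)$ at the finite places. Two examples of weight one on $M_r^{\an}$ are
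\[
P:=-\frac1r\ln D(\Lambda)\quad\text{(the Taguchi metric)}\qquad\text{and}\qquad\delta:=\frac1{w_0}\ln|\Delta| .
\]
We put $P=-\infty$ on the boundary.

A \emph{model metric} is one induced by a $\QQ$-line bundle on a projective model. We also allow real linear combinations of these. Maxima and minima of finitely many model metrics on one $\QQ$-line bundle are model metrics. If finitely many sections $F_i$ of weights $w_i$ have no common zero, then $\max_i w_i^{-1}\ln|F_i|$ is a semipositive model metric. Arithmetic intersection numbers of model metrics are intersection numbers on projective models over $C$, multiplied by $\ln q$.

Model metrics $f_1,\dots,f_m$ on a projective variety of dimension $m$ define a signed measure $dd^cf_1\wedge\dots\wedge dd^cf_m$ with finite support \cite{CL}. We write $\MA(f)$ when all $f_i$ equal $f$. We use the following standard facts.
\begin{itemize}
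\item[(a)] The total mass is the geometric intersection number. The measure is positive if the $f_i$ are semipositive. Nowhere dense Zariski closed subsets have no mass.
\item[(b)] If $f_0$ has weight zero, then $f_0\cdot f_1\cdots f_m=\int f_0\,dd^cf_1\wedge\dots\wedge dd^cf_m$. This integral is symmetric in any two arguments of weight zero.
\item[(c)] The measure is defined locally on analytic spaces and satisfies the projection formula for finite morphisms. It vanishes on any open set where $f_1$ is a multiple of $\ln|F|$ with $F$ invertible (see \cite{CLD} and \cite[\S4]{Vil}).
\end{itemize}

On $\oM_r$ we abbreviate
\[
\langle f_1\cdots f_r\rangle_r:=\frac{f_1\cdots f_r}{\deg(\omega^{r-1})}.
\]
Let $r\ge2$, and let $f$ be a model metric of weight one. Intersecting with $\dv\Delta$ gives $f^r=w_0^{-1}f^{r-1}\cdot\dv\Delta+\int(f-\delta)\MA(f)$. Since $\deg(\omega^{r-1})=w_0^{-1}\deg(\omega^{r-2}\cdot\dv\Delta)$, Lemma~\ref{lem:div} turns this into
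\begin{equation}\label{eqn:induction}
\langle f^r\rangle_r=\langle f^{r-1}\rangle_{r-1}+\frac1{\deg(\omega^{r-1})}\int(f-\delta)\MA(f).
\end{equation}

Call a metric of weight one, with values in $\RR\cup\{-\infty\}$, \emph{admissible} if it is the pointwise limit of a decreasing sequence of semipositive model metrics. By (a) and (b), intersection numbers decrease along such sequences. We define the intersection number of admissible metrics as the limit, which lies in $\RR\cup\{-\infty\}$. It does not depend on the sequences. Indeed, if $f^{(n)}$ and $f'^{(n)}$ decrease to the same limit, then for given $n'$ and $\epsilon>0$ compactness gives $f^{(n)}\le f'^{(n')}+\epsilon$ for large $n$. This is the usual definition by energy (cf.\ \cite{BFJ,BK,CG}). It applies equally on subvarieties, and the projection formula persists in the limit.

\subsection{Successive minima}

For $N\ge1$ define metrics of weight one on $\oM_r^{\an}$ by
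\[
x_N(\Lambda):=-\ln\min\big\{\rho\ \big|\ \dim_{\FF_q}\{\lambda\in\Lambda:|\lambda|\le\rho\}\ge N\big\},\qquad
u_N:=\sum_{j=1}^N\frac{q^j-q^{j-1}}{q^N-1}\,x_j .
\]
These definitions do not involve $r$. The link between successive minima and the coefficients of the exponential function, used in the next proof, is well known (cf.\ \cite{Gek}).

\begin{lem}\label{lem:minima}
${}$
\begin{itemize}
\item[(1)] We have $0\le x_N-x_{N+1}\le\ln|a_0|$. On lattices of rank $r'$ we have $x_{N+r'd}\le x_N-\ell$.
\item[(2)] The metric $u_N$ is a semipositive model metric. Hence $x_N$ is a model metric.
\item[(3)] For $r\ge2$ and any model metrics $f_3,\dots,f_r$,
\[
(x_N-x_{N+1})\,dd^cu_N\wedge dd^cf_3\wedge\dots\wedge dd^cf_r=0.
\]
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $\rho=e^{-x_N}$. Multiplying a lattice vector of absolute value $\rho$ by $a_0$ gives the first claim. The open ball of radius $\rho$ in $k_\infty\Lambda$ has index $Q^{r'}$ in the open ball of radius $Q\rho$. The former meets $\Lambda$ in dimension less than $N$, so the latter meets it in dimension less than $N+r'd$.

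(2) Write the exponential function of $\Lambda$ as $\sum_{i\ge0}\alpha_iX^{q^i}$. Its functional equation with respect to $a_0$ shows that $\alpha_i\in S_r\otimes k$ has weight $q^i-1$. Its zeros are the points of $\Lambda$. So the least concave majorant of the points $(q^i,\ln|\alpha_i|)$ has slope $x_j$ on $[q^{j-1},q^j]$, and its value at $q^N$ is $(q^N-1)u_N$. The vertices occur at $i=0$ and at those $i$ with $x_i>x_{i+1}$. By (1), there is one with $N\le i\le N+rd$.

Therefore $(q^N-1)u_N$ is the maximum, over $0\le i\le N\le j\le N+rd$, of the linear interpolation at $q^N$ between $(q^i,\ln|\alpha_i|)$ and $(q^j,\ln|\alpha_j|)$. This writes $u_N$ as a finite maximum of functions $w^{-1}\ln|F|$, where $F$ is a monomial of weight $w$ in the $\alpha_i$. These monomials have no common zero, because $u_N$ is finite everywhere.

(3) On the open set $\{x_N>x_{N+1}\}$ the polygon has a vertex at $q^N$. So $\alpha_N$ is invertible there, and $(q^N-1)u_N=\ln|\alpha_N|$. Now apply (c).
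\end{proof}

\subsection{Approximation of the Taguchi metric}\label{sec:approx}

A vector bundle $E$ of rank $r$ on $C$ is given by a pair $(\Pi,B)$, where $\Pi\subset k^r$ is a projective $A$-module and $B\subset k_\infty^r$ is an $O_\infty$-lattice. Then $H^0(E)=\Pi\cap B$. We write $E(m):=E(m\infty)$ and $\chi(E):=h^0(E)-h^1(E)$, with dimensions taken over $\FF_q$.

Let $\Lambda\cong\Pi$ be the period lattice at $z\in\Omega^r$. The absolute value gives a norm on $k_\infty^r$. Choose a basis of $O_\infty^r$ which is orthogonal for this norm \cite[\S2.1]{Wei25}, and let $e^{\gamma_1},\dots,e^{\gamma_r}$ be the lengths of its vectors. By definition $\im(z)=e^{\gamma_1+\dots+\gamma_r}$, and $\Vert\Pi\Vert_A$ is the generalized index $[A^r:\Pi]$. Let $E_v$ be the bundle given by $\Pi$ and the ball of radius $e^v$. By Riemann--Roch,
\begin{equation}\label{eqn:RR}
\chi(E_v)=\chi_0+d\sum_{i=1}^r\Big\lfloor\frac{v-\gamma_i}{\ell}\Big\rfloor,\qquad\chi_0:=r(1-g)-\log_q\Vert\Pi\Vert_A .
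\end{equation}
For $N\in\ZZ$, define on $M_r^{\an}$
\[
y_N:=-\min\{v\mid\chi(E_v)\ge N\},\qquad t_N:=(1-q^{-1})\sum_{j\ge0}q^{-j}y_{N-j},
\]
and put $t_N=-\infty$ on the boundary. Then $y_{N+rd}=y_N-\ell$. At a given point of $M_r^{\an}$ we have $x_N=y_N$ for all large $N$, because $h^1(E_v)=0$ for large $v$.

Put $\varepsilon_A:=(g-1)\ln q+\ell/2$. For every integer $a$,
\begin{equation}\label{eqn:P}
P=\frac1{rd}\sum_{N=a+1}^{a+rd}y_N+\frac ar\ln q+\varepsilon_A+\frac\ell2 .
\end{equation}
Indeed, the right side does not depend on $a$, so we may take $a=\chi(E_0)$. The numbers $-y_N$ in the sum are then the representatives of the $\gamma_i$ modulo $\ell$ in $(0,\ell]$, each repeated $d$ times. By \eqref{eqn:RR} their sum is $d\sum\gamma_i+(a-\chi_0+rd)\ell$, which gives \eqref{eqn:P}.

\begin{lem}\label{lem:admissible}
For $i\in\ZZ$ there are constants $\epsilon_n\to0$ such that $u_{i+nrd}+n\ell+\epsilon_n$ decreases to $t_i$ on $\oM_r^{\an}$. Hence the $t_i$ and $P$ are admissible.
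\end{lem}

\begin{proof}
By Lemma~\ref{lem:minima}~(1), we have uniformly on $\oM_r^{\an}$
\[
u_{N+rd}=\sum_{j=1}^N\frac{q^j-q^{j-1}}{q^N-1}\,x_{j+rd}+O(Nq^{-N})\le u_N-\ell+O(Nq^{-N}).
\]
The errors are summable, which gives the $\epsilon_n$. The limit is $t_i$ on $M_r^{\an}$, since $x_N=y_N$ for large $N$. It is $-\infty$ on lattices of rank $r'<r$, again by Lemma~\ref{lem:minima}~(1). By \eqref{eqn:P}, $P$ differs by a constant from the mean of $t_1,\dots,t_{rd}$.
\end{proof}

\section{The Monge--Amp\`ere measure of a successive minimum}\label{sec:MA}

In this section and the next, $r\ge2$.

\subsection{A rearrangement lemma}

\begin{lem}\label{lem:rearrange}
Let $f_1,\dots,f_m$ and $f_1',\dots,f_m'$ be model metrics on a line bundle over a projective variety. Suppose that at every point the two lists of values agree up to permutation. Then $\sum\MA(f_i)=\sum\MA(f_i')$.
\end{lem}

\begin{proof}
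Both lists can be sorted by repeatedly replacing a pair $(f,f')$ by $(f_+,f_-):=(\max(f,f'),\min(f,f'))$. So it suffices to show that
\[
\MA(f_+)+\MA(f_-)-\MA(f)-\MA(f')=0 .
\]
Put $\alpha=f_+-f$ and $\beta=f_+-f'$, so that $f_-=f_+-\alpha-\beta$. After expanding, every surviving term contains $dd^c\alpha\wedge dd^c\beta$. For any model function $F$, (b) gives
\[
\int F\,dd^c\alpha\wedge dd^c\beta\wedge\cdots=\int\alpha\,dd^cF\wedge dd^c\beta\wedge\cdots .
\]
This is zero by (c), since $\beta$ vanishes on the open set $\{\alpha\ne0\}$. Model functions are dense among continuous functions, so each term is the zero measure.
\end{proof}

\subsection{The measure}

For an $O_\infty$-lattice $B\subset k_\infty^r$, let $z_B\in\Omega^r$ be the Gauss point attached to a basis of $B$. It depends only on the homothety class of $B$, and it is the image of that vertex under the section of the building map (see \cite[\S3.2]{Wei25}). For $E=(\Pi,B)$, let $z_E$ be the image of $z_B$ in $\GL(\Pi)\backslash\Omega^r$.

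If $E(-1)\subset E'\subset E$ and $E/E'$ has length $i$, put $\mu(E'):=(-1)^iQ^{i(i-1)/2}$. This is the M\"obius function of the lattice of subspaces of the fiber $E/E(-1)$. Define
\[
\nu_N(E):=(-1)^{r-1}\sum_{E(-1)\subset E'\subset E}\mu(E')\,\one[h^0(E')\ge N].
\]

\begin{prop}\label{prop:MA}
On $\oM_r^{\an}$ we have
\[
\MA(x_N)=(q-1)\sum_E\frac{\nu_N(E)}{\#\Aut E}\,[z_E],
\]
where $E$ runs through the isomorphism classes of bundles of rank $r$, and $[z]$ denotes the Dirac measure at $z$. If $\nu_N(E)\ne0$, then $H^0(E)$ generates the fiber of $E$ at $\infty$, and $h^0(E(-1))<N\le h^0(E)$.
\end{prop}

\begin{proof}
We first work on $\Omega^r$, with $\Pi$ fixed. Regard the elements of $\Pi$ as linear forms on $\PP^{r-1}$. For a finite $\FF_q$-subspace $U\ne0$ of $\Pi$, put $f_U:=\max_{\lambda\in U}\ln|\lambda|$.

If $U$ spans $k_\infty^r$, then $f_U$ is the standard metric on $\Ocal(1)$ attached to the lattice $B=O_\infty U$, so $\MA(f_U)=[z_B]$. Otherwise $f_U$ is pulled back from a projective space of smaller dimension. On a blow-up which resolves the linear projection, it is a semipositive metric whose measure has total mass zero. So $\MA(f_U)=0$ on $\Omega^r$.

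Fix a relatively compact open subset $\Omega'\subset\Omega^r$. If $W\subset\Pi$ is a sufficiently large finite subspace, then on $\Omega'$
\[
-x_N=f:=\min\{f_U\mid U\subset W,\ \dim U=N\}.
\]
Define integers $c(0)=0,c(1),c(2),\dots$ recursively by the condition that
\[
\sum_{U\subset V}c(\dim U)=\one[\dim V\ge N]
\]
for every finite $\FF_q$-space $V$. At any point, we may take $V=\{\lambda\in W:\ln|\lambda|\le v\}$. This gives
\[
\one[f\le v]=\sum_{0\ne U\subset W}c(\dim U)\,\one[f_U\le v]\qquad\text{for all }v\in\RR.
\]
After moving the terms with $c(\dim U)<0$ to the left, this says that two lists of functions agree pointwise up to permutation. This remains true when each function is replaced by its maximum with $f_W-M$, for a constant $M\in\ZZ\ell$. That replacement makes them model metrics on $\Ocal(1)$, and for large $M$ it does not change them on $\Omega'$. By Lemma~\ref{lem:rearrange} and (c),
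\[
\MA(f)=\sum_B\Big(\sum_{U\subset W,\ O_\infty U=B}c(\dim U)\Big)[z_B]\qquad\text{on }\Omega'.
\]
By Nakayama's lemma, a subspace $U\subset B$ satisfies $O_\infty U=B$ exactly when it generates $B/\pi B$. M\"obius inversion therefore shows that the inner sum is
\[
\sum_{\pi B\subset B'\subset B}\mu(B')\,\one[\dim(W\cap B')\ge N].
\]
Only finitely many points $z_B$ lie in $\Omega'$. For these, and for large $W$, we may replace $W$ by $\Pi$. As $\MA(x_N)=(-1)^{r-1}\MA(f)$, we obtain $\MA(x_N)=\sum_B\nu_N(\Pi,B)[z_B]$ on $\Omega^r$.

The stabilizer of $z_B$ in $\GL(\Pi)$ is $\Aut E$, and the kernel of the action on $\Omega^r$ is $\FF_q^\times$. So the quotient map is finite of degree $\#\Aut E/(q-1)$ near $z_B$. The formula now follows from (c), since the boundary has no mass by (a).

If $\nu_N(E)\ne0$, the inner sum above is non-empty, so $H^0(E)$ generates the fiber. The inequalities follow from $\sum_{E'}\mu(E')=0$.
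\end{proof}

\begin{rem}\label{rem:support}
Suppose that $\nu_N(E)\ne0$. Then $E$ contains $\Ocal_C^r$. Hence $h^1(E)\le rg$, so that $\chi(E)=N+O(1)$, and $h^1(E(m))=0$ for $m\ge2g$. Every quotient bundle of $E$ has non-negative degree, so every line subbundle has degree at most $\deg E$. Thus $h^0(E(m))=0$ for $m<-2N$ once $N$ is large. For each $N$ there are only finitely many such $E$.
\end{rem}

\section{Averaging the Kronecker limit formula}\label{sec:average}

We now evaluate the integral in \eqref{eqn:induction} for $f=x_N$. Implied constants depend only on $A$ and $r$.

\subsection{The limit formula at a vertex}

Wei's limit formula (\cite{Wei20}, and \cite[\S5.1]{Wei25} for Berkovich points) can be stated as follows. For a period lattice $\Lambda$ of any rank $r\ge 1$, the series $\zeta_\Lambda(s):=\sum_{0\ne\lambda\in\Lambda}|\lambda|^{-s}$ continues meromorphically, and
\begin{equation}\label{eqn:KLF}
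\zeta_\Lambda(0)=-1,\qquad\zeta_\Lambda'(0)=-\delta(\Lambda).
\end{equation}
For a vector bundle $E$, put $\theta(E):=q^{h^0(E)}-q^{\chi(E)}=q^{\chi(E)}(q^{h^1(E)}-1)$.

\begin{lem}\label{lem:vertex}
If $\nu_N(E)\ne0$, then
\[
(x_N-\delta)(z_E)=\ell\sum_{m\in\ZZ}\big(\theta(E(m))-\one[m<0]\big).
\]
\end{lem}

\begin{proof}
Write $E=(\Pi,B)$. Scale $\Lambda$ so that the primitive vectors of $B$ have absolute value one. Then $x_N(\Lambda)=0$ by the last statement of Proposition~\ref{prop:MA}, and
\[
\zeta_\Lambda(s)=(1-Q^{-s})\sum_{m\in\ZZ}\big(q^{h^0(E(m))}-1\big)Q^{-ms}.
\]
Substitute $q^{h^0}-1=\theta+q^\chi-1$, and treat $m<0$ and $m\ge0$ separately. The two geometric series coming from $q^{\chi(E(m))}$ cancel as rational functions of $Q^{-s}$. So for $\re(s)<r$,
\[
\zeta_\Lambda(s)=-1+(1-Q^{-s})\sum_{m\in\ZZ}\big(\theta(E(m))-\one[m<0]\big)Q^{-ms}.
\]
Differentiate at $s=0$ and use \eqref{eqn:KLF}.
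\end{proof}

\subsection{Siegel's mass formula}

Let $\xi(s):=q^{s(g-1)}\zeta_C(s)$ be the completed zeta function of $C$, so that $\xi(s)=\xi(1-s)$. Let $\beta_r$ be the sum of $1/\#\Aut E$ over the bundles of rank $r$ and a given degree. Siegel's formula (see \cite{HN}) says that $\beta_r$ does not depend on the degree, and that
\begin{equation}\label{eqn:mass}
\beta_1=\frac{\#\Pic^0(C)}{q-1},\qquad\beta_r=\beta_{r-1}\,q^{(r-1)(g-1)}\xi(r).
\end{equation}

Fix a line bundle $L$ and an integer $n$. Consider the groupoid of surjections $E\to L$, where $E$ has rank $r$ and $\chi(E)=n$. Classifying them by the kernel $G$, we find that its mass is
\[
\sum_G\frac{\#\Ext^1(L,G)}{\#\Aut G\cdot\#\Hom(L,G)}=\beta_{r-1}\,q^{(r-1)(g-1)+r\chi(L)-n}.
\]
Write $\Av_{L,n}$ for the average over this groupoid. Thus $G$ is chosen with weight $1/\#\Aut G$, and then the extension class is chosen uniformly.

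By Serre duality, $\sum_Lq^{s\chi(L)}(q^{h^1(L)}-1)=(q-1)\xi(s)$ for $\re(s)>1$, where $L$ runs through $\Pic(C)$. Hence
\begin{equation}\label{eqn:p}
p(L):=\frac{q^{r\chi(L)}(q^{h^1(L)}-1)}{(q-1)\,\xi(r)}\quad\text{satisfies}\quad\sum_Lp(L)=1,\quad\ \ln q\sum_Lp(L)\chi(L)=\frac{\xi'(r)}{\xi(r)}.
\end{equation}

\begin{lem}\label{lem:unfold}
For every bounded function $F$ on bundles of rank $r$, and all $m,n\in\ZZ$,
\[
\sum_{\chi(E)=n}\frac{\theta(E(m))\,F(E)}{\#\Aut E}=\beta_r\sum_Lp(L(m))\,\Av_{L,n}(F).
\]
\end{lem}

\begin{proof}
Let $\Kcal$ be the canonical bundle of $C$. The number of non-zero maps $E(m)\to\Kcal$ is $q^{h^1(E(m))}-1$. For a unique $L$, such a map factors in exactly $q-1$ ways as a surjection $E(m)\to L(m)$ followed by a non-zero map $L(m)\to\Kcal$. So the left side equals
\[
\frac{q^{n+rmd}}{q-1}\sum_L\big(q^{h^1(L(m))}-1\big)\,\beta_{r-1}\,q^{(r-1)(g-1)+r\chi(L)-n}\Av_{L,n}(F).
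\]
Now use \eqref{eqn:mass}.
\end{proof}

Call a surjection $E\to L$ \emph{generic} if every map $E\to\Kcal(1)$ vanishes on its kernel $G$.

\begin{lem}\label{lem:generic}
For every $L$ and $n$, the proportion of non-generic surjections is at most $q^{g+rd-n}$.
\end{lem}

\begin{proof}
A non-zero map $G\to\Kcal(1)$ extends to $E$ exactly when it kills the extension class. The induced map $\Ext^1(L,G)\to\Ext^1(L,\Kcal(1))$ is surjective, because $G\to\Kcal(1)$ has torsion cokernel. So a given non-zero map extends with probability $q^{-h^0(L(-1))}\le q^{-\chi(L(-1))}$.

The number of non-zero maps is $q^{h^1(G(-1))}-1$. If $r\ge3$, its average over $G$ is $q^{-\chi(G(-1))}$, by Lemma~\ref{lem:unfold} in rank $r-1$ with $F=1$. If $r=2$, it is at most $q^{g-\chi(G(-1))}$, since a line bundle with $h^1>0$ has $h^0\le g$. Finally, $\chi(G(-1))+\chi(L(-1))=n-rd$.
\end{proof}

\subsection{The average}

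Put
\[
b(L):=h^0(L)-h^0(L(-1))\qquad\text{and}\qquad\varrho:=\prod_{i=1}^{r-1}(Q^i-1).
\]

\begin{lem}\label{lem:cusp}
Uniformly in $L$, we have $\sum_{n\in\ZZ}\Av_{L,n}(\nu_N)=\varrho\,b(L)+O(q^{-N})$.
\end{lem}

\begin{proof}
Let $E\to L$ be generic with $\chi(E)=n$. A bundle $E'$ between $E(-1)$ and $E$ corresponds to a subspace $S$ of the fiber of $E$ at $\infty$, of some codimension $i(S)$. Let $H$ be the hyperplane given by the fiber of $G$. The image $L_S$ of $E'$ in $L$ is $L(-1)$ if $S\subset H$, and is $L$ otherwise. By genericity, every map $E'\to\Kcal$ factors through $L_S$. So $h^1(E')=h^1(L_S)$, and $\nu_N(E)$ equals
\[
\nu_N^*(L,n):=(-1)^{r-1}\sum_S\mu(S)\,\one[n+e(S)\ge N],\qquad e(S):=h^1(L_S)-d\,i(S).
\]

Put $R(X):=\prod_{i=1}^{r-1}(1-Q^iX)$. By the $Q$-binomial theorem, the sum of $\mu(S)X^{i(S)}$ over all $S$ is $(1-X)R(X)$, and the sum over $S\subset H$ is $-XR(X)$. Since $h^1(L(-1))-d=h^1(L)-b(L)$, we get
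\[
\sum_S\mu(S)X^{e(S)}=X^{h^1(L)}\big(1-X^{-b(L)}\big)R(X^{-d}).
\]
This Laurent polynomial vanishes at $X=1$. Its derivative there gives
\[
\sum_n\nu_N^*(L,n)=(-1)^{r-1}\sum_S\mu(S)\,e(S)=(-1)^{r-1}b(L)R(1)=\varrho\,b(L).
\]

If $b(L)=0$, the polynomial is zero, and so is $\nu_N^*(L,\cdot)$. Otherwise $h^0(L)>0$, so $h^1(L)\le g$ and $e(S)=O(1)$. Thus $\nu_N^*(L,n)$ vanishes unless $n=N+O(1)$. The same holds for $\nu_N$ by Remark~\ref{rem:support}. Both functions are uniformly bounded. So Lemma~\ref{lem:generic} shows that replacing $\nu_N$ by $\nu_N^*$ costs $O(q^{-N})$.
\end{proof}

\begin{prop}\label{prop:average}
On $\oM_{r,k}$ we have $\deg(\omega^{r-1})=(q-1)(-1)^rZ_r(0)$, and
\[
\lim_{N\to\infty}\Big(\langle x_N^r\rangle_r-\langle x_N^{r-1}\rangle_{r-1}\Big)=\frac{\xi'(r)}{\xi(r)} .
\]
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:unfold} and \ref{lem:cusp}, we have uniformly in $m$
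\begin{equation}\label{eqn:theta-av}
\sum_E\frac{\nu_N(E)\,\theta(E(m))}{\#\Aut E}=\beta_r\varrho\sum_Lp(L)\,b(L(-m))+O(q^{-N}).
\end{equation}
The total mass $V:=\sum_E\nu_N(E)/\#\Aut E$ equals $\deg(\omega^{r-1})/(q-1)$, so it does not depend on $N$. As $m\to-\infty$, we have $\theta(E(m))\to1$ and $b(L(-m))\to d$. Letting $m\to-\infty$ and then $N\to\infty$ in \eqref{eqn:theta-av} gives $V=\beta_r\varrho d$. By \eqref{eqn:mass} and the functional equation, this is $(-1)^rZ_r(0)$.

Now put $M=2N$, with $N$ large. For $E$ in the support of $\nu_N$ and $m<-M$, Remark~\ref{rem:support} gives $\theta(E(m))-1=-q^{\chi(E)+rmd}$. So Lemma~\ref{lem:vertex} yields
\[
(x_N-\delta)(z_E)=\ell\sum_{m\ge-M}\theta(E(m))-\ell M+O(q^{-N}).
\]
The sum $\sum_E|\nu_N(E)|/\#\Aut E$ is $O(1)$, since only $O(1)$ degrees occur. The left side of \eqref{eqn:theta-av} and its main term both vanish for $m\ge2g$, so only $O(N)$ values of $m\ge-M$ contribute. Moreover,
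\[
\sum_{m\ge-M}b(L(-m))=h^0(L(M))=Md+\chi(L)+h^1(L(M)).
\]
Summing \eqref{eqn:theta-av} over $m\ge-M$ and using Proposition~\ref{prop:MA}, we find
\[
\frac1{\deg(\omega^{r-1})}\int(x_N-\delta)\MA(x_N)=\frac\ell d\sum_Lp(L)\big(\chi(L)+h^1(L(M))\big)+O(Nq^{-N}).
\]
The terms $h^1(L(M))$ disappear in the limit by dominated convergence. The result follows from \eqref{eqn:p} and \eqref{eqn:induction}.
\end{proof}

\section{The arithmetic volume: level one}\label{sec:level1}

It remains to pass from $x_N$ to $P$. For $1\le m\le r$, put
\[
p_m:=\frac{Q^m}{Q^m-1},\qquad c_m:=2p_m-1=\frac{Q^m+1}{Q^m-1},\qquad b_{r,m}:=\binom rm\Big(\frac mr\Big)^m\Big(1-\frac mr\Big)^{r-m},
\]
with $b_{r,r}=1$.

\subsection{A cyclic Klyachko algebra}

Consider a real vector space with a linear form, called the weight, and a symmetric $r$-linear form $\langle\cdots\rangle$. Let $e$ be an element of weight zero such that $\langle ef_2\cdots f_r\rangle$ is always the product of the weights of the $f_i$. For homogeneous elements of the symmetric algebra, write $F\equiv F'$ if $\langle FG\rangle=\langle F'G\rangle$ for every $G$ of complementary degree.

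The relations in the next lemma are a cyclic version of those of the $Q$-Klyachko algebra of Nadeau--Tewari \cite{NT}; see \cite{Liu} for the connection of that algebra with Deligne--Lusztig varieties. The proof is modeled on the parking procedures attached to it (cf.\ \cite{Nad}).

\begin{lem}\label{lem:klyachko}
Let $T_j$ $(j\in\ZZ)$ be elements of weight one with $T_{j+r}=T_j-\ell e$, and put $X_j:=(QT_j-T_{j-1})/(Q-1)$. If $r\ge2$, suppose that $T_j(X_j-X_{j+1})\equiv0$ for all $j$. Set
\[
\widetilde X_j:=X_j+\frac{(j-\frac12)\ell}{r}\,e,\qquad S:=\frac1r\sum_{j=1}^r\widetilde X_j .
\]
Then for every $j$,
\[
\langle S^r\rangle=\langle\widetilde X_j^r\rangle+\frac\ell2\sum_{m=1}^{r-1}(1-b_{r,m})\,c_m .
\]
\end{lem}

\begin{proof}
The case $r=1$ is trivial, so let $r\ge2$. The elements $\widetilde X_j$ and $\widetilde T_j:=T_j+(j\ell/r)e$ depend only on $j$ modulo $r$. Put $\Theta:=\langle\widetilde T_1\cdots\widetilde T_r\rangle$. We express both sides in terms of $\Theta$.

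Let $I=\{a+1,\dots,a+m\}$ with $m\le r$, and put $T^I:=T_{a+1}\cdots T_{a+m-1}$. After multiplication by $T^I$, all the $X_i$ with $i\in I$ become equivalent. Since $(Q-1)\sum_{i=1}^mQ^{i-1}X_{a+i}=Q^mT_{a+m}-T_a$, we get
\begin{equation}\label{eqn:move}
T^IX_i\equiv T^I\big(p_mT_{a+m}+(1-p_m)T_a\big),\qquad i\in I.
\end{equation}

\emph{Step 1: the power of $\widetilde X_j$.} Start with $I=\{j\}$ and apply \eqref{eqn:move} $r$ times with $i=j$. At the $m$-th step, the interval grows to the right with coefficient $p_m$, or to the left with coefficient $1-p_m$. If it always grows to the right, the final product is $T_j\cdots T_{j+r-1}$. Each move to the left lowers the first index of the final product by one, and so raises its value by $\ell$. Hence $\langle X_j^r\rangle=\langle T_j\cdots T_{j+r-1}\rangle+\ell\sum_{m=1}^r(1-p_m)$. Equivalently,
\begin{equation}\label{eqn:Xr}
\langle\widetilde X_j^r\rangle=\Theta-\frac\ell2\sum_{m=1}^rc_m .
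\end{equation}

\emph{Step 2: a recursion for the powers of $S$.} Let $J$ be a proper subset of $\ZZ/r\ZZ$, and put $\widetilde T_J:=\prod_{j\in J}\widetilde T_j$. Joining $j$ to $j+1$ for each $j\in J$ divides $\ZZ/r\ZZ$ into $r-\#J$ arcs. The product of $e$ with any element of weight zero is $\equiv0$. So summing \eqref{eqn:move} over an arc $I=\{a+1,\dots,a+m\}$ of $J$ gives
\begin{equation}\label{eqn:arc}
\widetilde T_J\sum_{i\in I}\widetilde X_i\equiv m\,\widetilde T_J\Big(p_m\widetilde T_{a+m}+(1-p_m)\widetilde T_a-\frac{m\,c_m\ell}{2r}\,e\Big).
\end{equation}

Let $w_m:=m^{m-1}/m!$, and let $\mathcal T(X):=\sum_{m\ge1}w_mX^m$ be the tree function. From $\mathcal T=X\exp(\mathcal T)$ we get $\mathcal T\cdot X\mathcal T'=X\mathcal T'-\mathcal T$. By symmetry in $m'$ and $m''$, it follows that
\begin{equation}\label{eqn:tree}
\sum_{m'+m''=m}w_{m'}w_{m''}\big(m'p_{m'}+m''(1-p_{m''})\big)=\sum_{m'+m''=m}m'\,w_{m'}w_{m''}=(m-1)w_m .
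\end{equation}
Let $w(J)$ be the product of $w_{\#I}$ over the arcs $I$ of $J$, and set
\[
F_n:=\frac{n!}{r^n}\sum_{\#J=n}w(J)\,\widetilde T_J\quad(0\le n<r),\qquad F_r:=\widetilde T_1\cdots\widetilde T_r .
\]
We claim that, for $0\le n<r$,
\begin{equation}\label{eqn:recursion}
SF_n\equiv F_{n+1}-\frac{\ell\,e}{2r^2}\cdot\frac{n!}{r^n}\sum_{\#J=n}w(J)\,\widetilde T_J\sum_{\text{arcs }I}(\#I)^2c_{\#I}.
\end{equation}
The terms containing $e$ come directly from \eqref{eqn:arc}. Suppose that $n+1<r$. A monomial $\widetilde T_{J'}$ with $\#J'=n+1$ arises by merging two adjacent arcs, of lengths $m'$ and $m''$, into one arc of $J'$. By \eqref{eqn:tree}, its coefficient is $n!\,r^{-n-1}w(J')\sum_I(\#I-1)$, where $I$ runs through the arcs of $J'$. The last sum is $n+1$, as required. For $n=r-1$, note that $F_{r-1}$ is the mean of the $r$ monomials $\widetilde T_J$, and apply \eqref{eqn:arc} with $m=r$.

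\emph{Step 3: summation.} Since $F_0=1$, iterating \eqref{eqn:recursion} gives $\langle S^r\rangle=\Theta-\frac\ell2\sum_{m=1}^rb'_mc_m$ for certain coefficients $b'_m$. An arc of length $m$ has $r$ possible positions, and the remaining arcs form a composition of $r-m$. Therefore
\[
b'_m=\frac{m^2w_m}{r}\sum_{n=0}^{r-1}\frac{n!}{r^n}\,[X^{r-m}]\,\mathcal T^{\,r-n-1}.
\]
For $m=r$ this equals $1$. Let $m<r$ and $v:=1-m/r$. Lagrange inversion gives $[X^i]\mathcal T^j=j\,i^{i-j-1}/(i-j)!$ for $0\le j\le i$ and $i\ge1$. Hence
\[
b'_m=\frac{m^m}{(r-m)^m}\sum_{n=m-1}^{r-1}\binom n{m-1}\frac{r-n-1}{r}\,v^n .
\]
The summand equals $\binom{n+1}mv^{n+1}-\binom nmv^n$. So the sum is $\binom rmv^r$, and $b'_m=b_{r,m}$. Comparison with \eqref{eqn:Xr} proves the lemma.
\end{proof}

\subsection{Passage to the limit}

Put $H_r(N):=\langle x_N^r\rangle_r+N\ln q$. For $r=1$ the space $\oM_1^{\an}$ is finite, and $x_N=y_N$ on it for large $N$. So $H_1(N)$ is eventually periodic. By Proposition~\ref{prop:average}, $H_r(N)$ is bounded for every $r$.

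\begin{prop}\label{prop:limit}
For every $r\ge1$, the number $\langle P^r\rangle_r$ is finite, and
\[
\langle P^r\rangle_r=\lim_{N\to\infty}\frac1d\sum_{i=1}^dH_r(N+i)-\frac{\ln q}2+r\varepsilon_A+\frac\ell2\sum_{m=1}^{r-1}(1-b_{r,m})\,c_m .
\]
\end{prop}

\begin{proof}
Let $W$ be an irreducible component of $\oM_{r,\CC_\infty}$. By (b), there is a unique symmetric $r$-linear form $\langle\cdots\rangle_W$ on model metrics such that $\langle x_1^r\rangle_W=\langle x_1^r\rangle_r$ and
\[
\langle f_1\cdots f_r\rangle_W=\frac1{\deg(\omega^{r-1}\cdot W)}\int_{W^{\an}}f_1\,dd^cf_2\wedge\dots\wedge dd^cf_r
\]
whenever $f_1$ has weight zero. The form $\langle\cdots\rangle_r$ is the average of these forms, weighted by the degrees of the components. Each of them extends to admissible metrics as in Section~\ref{sec:int}.

Fix integers $i_1,\dots,i_r$. By Lemma~\ref{lem:admissible}, the numbers
\begin{equation}\label{eqn:mixed}
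\big\langle(u_{i_1+nrd}+n\ell)\cdots(u_{i_r+nrd}+n\ell)\big\rangle_W
\end{equation}
are bounded above and tend to $\langle t_{i_1}\cdots t_{i_r}\rangle_W$ as $n\to\infty$. By Lemma~\ref{lem:minima}~(1), the function $u_N-u_{N+1}$ is bounded uniformly in $N$. So by (a) and (b), changing the indices $i_j$ changes \eqref{eqn:mixed} by an amount bounded in $n$. Also,
\begin{equation}\label{eqn:xu}
x_N=\frac{(q^N-1)u_N-(q^{N-1}-1)u_{N-1}}{q^N-q^{N-1}}
\end{equation}
is an affine combination with bounded coefficients. Hence \eqref{eqn:mixed} differs by a bounded amount from $\langle(x_{nrd}+n\ell)^r\rangle_W$. The weighted average of the latter over $W$ is $H_r(nrd)$, which is bounded. It follows that every $\langle t_{i_1}\cdots t_{i_r}\rangle_W$ is finite.

Thus $\langle\cdots\rangle_W$ extends multilinearly to the span of the $t_i$ and the constant function $e=1$. The extension is well defined, because any linear relation among these functions can be rearranged into an equality of two admissible metrics. The span contains $P$ and $y_i=(qt_i-t_{i-1})/(q-1)$. By \eqref{eqn:xu}, intersection numbers involving $x_{i+nrd}+n\ell$ converge to the corresponding ones involving $y_i$.

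The connected space $(W\cap M_r)^{\an}$ lies in a single quotient $\GL(\Pi)\backslash\Omega^r$. Let $a$ be the integer $\chi_0$ of \eqref{eqn:RR} for this $\Pi$. Then $\chi(E_v)\equiv a\bmod d$ for every $v$. So on $W$ we have
\[
y_{a+jd-i}=y_{a+jd}=:X_j\qquad(0\le i<d).
\]
Put $T_j:=t_{a+jd}=(1-Q^{-1})\sum_{i\ge0}Q^{-i}X_{j-i}$. Then $X_j=(QT_j-T_{j-1})/(Q-1)$ and $T_{j+r}=T_j-\ell$. Passing to the limit in Lemma~\ref{lem:minima}~(3) gives $T_j(X_j-X_{j+1})\equiv0$. So Lemma~\ref{lem:klyachko} applies, and by \eqref{eqn:P} we have $P=S+(a/r)\ln q+\varepsilon_A$. For $N=a+jd-i$ with $0\le i<d$, we obtain
\[
\langle P^r\rangle_W=\langle y_N^r\rangle_W+\Big(N+i-\frac d2\Big)\ln q+r\varepsilon_A+\frac\ell2\sum_{m=1}^{r-1}(1-b_{r,m})\,c_m .
\]
Over $d$ consecutive values of $N$, the mean of $i-d/2$ is $-1/2$. Averaging over these values and over $W$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:volume}]
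Let $r=1$. Then $\Delta$ is a nowhere vanishing section on $\oM_1$, so $\langle P\rangle_1$ is the mean of $P-\delta$ over the homothety classes of lattices of rank one. The sum of $D(\Lambda)^s\zeta_\Lambda(s)$ over these classes is $(q-1)\zeta_A(s)$. By \eqref{eqn:KLF}, we get $\langle P\rangle_1=-\zeta_A'(0)/\zeta_A(0)$.

For general $r$, Propositions~\ref{prop:average} and \ref{prop:limit} give
\[
\langle P^r\rangle_r=\langle P\rangle_1+\sum_{m=1}^{r-1}\Big(\frac{\xi'(m+1)}{\xi(m+1)}+\varepsilon_A+\frac\ell2c_m\Big)-\sigma_r(Q).
\]
Since $\zeta_A(s)=(1-Q^{-s})\,q^{-s(g-1)}\xi(1-s)$, the term in parentheses equals $-\zeta_A'(-m)/\zeta_A(-m)$.
\end{proof}

\begin{rem}
Here is a direct check of the constant. For $A=\FF_q[t]$, the scheme $\oM_r$ is a weighted projective space with coordinates $g_i=g_i(t)$, and $x_1=\max_i(\ln|g_i|-q^i\ln q)/(q^i-1)$. Hence $\langle x_1^r\rangle_r=-Z_r'(0)/Z_r(0)$, and \eqref{eqn:volume} says that $\langle x_1^r\rangle_r-\langle P^r\rangle_r=\sigma_r(q)$. For $r=2$ the quotient of the tree is a half-line. At its $n$-th vertex $(n\ge1)$ we have $x_1-P=(n/2)\ln q$, and the invariant probability measure has mass $(q^2-1)/(2q^{n+1})$. The sum of the products is $(q+1)\ln q/(4(q-1))$, which is $\sigma_2(q)$.
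\end{rem}

\section{The arithmetic volume: arbitrary level}\label{sec:level}

Write $V:=(\AA^\infty)^r$, viewed as a space of column vectors. Let $S(\,\cdot\,)$ denote the space of $\QQ$-valued locally constant functions with compact support.

\subsection{Line bundles attached to Schwartz functions}\label{sec:radii}

Let $\Fcal$ be the union of the function fields of the moduli varieties over $k$ with full level structure. Over $\Fcal$ we have the universal Drinfeld module $\varphi$, on which we fix a coordinate. We also have an $A$-linear map $\eta$ from $V$ onto its torsion, with kernel $\hA^r$.

For each compact open subgroup $Y\subset V$, we define an additive map $\eta_Y:V\to\Fcal$ with kernel $Y$ by the rules
\[
\eta_{a\hA^r}(x)=a\,\eta(x/a)\quad(0\ne a\in A),\qquad\eta_Y=F_{Y',Y}\circ\eta_{Y'}\quad(Y'\subset Y),
\]
where
\[
F_{Y',Y}(X):=X\prod_{0\ne h\in\eta_{Y'}(Y)}(1-X/h).
\]
The rules are consistent, because an additive polynomial with derivative one is determined by its roots. If $aY\subset Y$, there is a unique additive polynomial $\varphi^Y_a$ with $\varphi_a^Y(\eta_Y(x))=\eta_Y(ax)$. For an $\hA$-lattice $Y$, this defines the Drinfeld module $\varphi^Y$ with Tate module $Y$. Its period lattice has covolume $D(\Lambda)/\vol(Y)$.

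Take any absolute value on $\Fcal$ which is at most one on $A$. An additive polynomial $F=\sum_iF_iX^i\ne0$ induces an increasing bijection $F_*(\rho):=\max_i|F_i|\rho^i$ of $\RR_{>0}$, and $(F\circ F')_*=F_*\circ F'_*$. For non-constant $a\in A$, the largest fixed point $R$ of $(\varphi_a)_*$ satisfies
\[
-\ln R=\max_{i\ge1}\frac{\ln|g_i(a)|}{q^i-1}.
\]
So $-\ln R$ is the metric defined by the model $(\oM_r,\omega)$, and it does not depend on $a$. The absolute value is centered in $M_r$ exactly when the right logarithmic slope of $(\varphi_a)_*$ at $R$ equals the degree of the polynomial $\varphi_a$. We call this \emph{good reduction}.

Define radii $R_Y$ by $R_{a\hA^r}=|a|R$ and $R_Y=(F_{Y',Y})_*R_{Y'}$. Conjugation by $F_*$ preserves the largest fixed point and the slope there. Therefore:
\begin{equation}\label{eqn:stable}
\parbox{0.82\textwidth}{if $aY\subset Y$ with $a$ non-constant, then $R_Y$ is the largest fixed point of $(\varphi_a^Y)_*$, and $\varphi_a^Y$ has good reduction if and only if $\varphi_a$ has.}
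\end{equation}
For a coset of $Y$, set
\[
\lambda(x+Y):=\begin{cases}-\ln R_Y&\text{if }x\in Y,\\-\ln^+\big(R_Y/|\eta_Y(x)|\big)&\text{if }x\notin Y.\end{cases}
\]

\begin{lem}\label{lem:additive}
The function $\lambda$ is finitely additive. So it defines a linear form on $S(V)$.
\end{lem}

\begin{proof}
Let $Y'\subset Y$, and put $H=\eta_{Y'}(Y)$ and $F=F_{Y',Y}$. We must show that $\lambda(x+Y)$ is the sum of $\lambda$ over the cosets of $Y'$ in $x+Y$. For $x\in Y$, this is the identity $R_Y=R_{Y'}\prod_{0\ne h\in H}\max(1,R_{Y'}/|h|)$.

For $x\notin Y$, choose $x$ in its coset so that $X=\eta_{Y'}(x)$ has minimal absolute value. Then $|X-h|=\max(|X|,|h|)$ for all $h\in H$, and $|F(X)|=F_*(|X|)$. If $|X|\ge R_{Y'}$, both sides vanish. Otherwise
\[
\frac{R_Y}{|F(X)|}=\prod_{h\in H}\frac{\max(R_{Y'},|h|)}{\max(|X|,|h|)}=\prod_{h\in H}\max\Big(1,\frac{R_{Y'}}{|X-h|}\Big).\qedhere
\]
\end{proof}

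Let $\oM(a)$ be the normalization of $\oM_r$ at full level $a$. For a non-zero $a$-torsion point $h$, the element $1/h$ is a rational section of $\omega$ on $\oM(a)$. It is regular outside the fibers above $a$, because $|h|\ge R$ whenever $|a|=1$. After a blow-up in those fibers, its polar divisor becomes a vertical $\QQ$-Cartier divisor with local function $\ln^+(R/|h|)$.

Decomposing $\phi\in S(V)$ into cosets of a small lattice $a\hA^r$, we see that $\lambda(\phi)$ comes from a model of $\omega^{\phi(0)}$ over $A$. Equip this model with the metric $\phi(0)P$ at $\infty$, and call the result $\Lcal(\phi)$. It depends linearly on $\phi$. It is the sum of $\phi(0)\,\ho$ and a vertical divisor supported at finite places. We define
\begin{equation}\label{eqn:omegaY}
\ho_Y:=\Lcal(\one_Y)+\frac1r\ln\vol(Y),
\end{equation}
where the constant is added to the metric at $\infty$. By \eqref{eqn:stable}, this is the metrized Hodge bundle of $\varphi^Y$ when $Y$ is an $\hA$-lattice.

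An intersection number with a vertical factor at a finite place does not depend on the metrics at $\infty$. Since $\ho^{\,r}$ is finite, we obtain a real-valued linear form $I$ on $S(\Mat_r(\AA^\infty))=S(V)^{\otimes r}$, given by
\[
I(\phi_1\otimes\dots\otimes\phi_r):=\frac{\Lcal(\phi_1)\cdots\Lcal(\phi_r)}{\deg(\omega^{r-1})}.
\]
By the projection formula, the quotient does not depend on the level or on the model. For $\gamma\in\GL_r(\AA^\infty)$, put $(\gamma\Phi)(x):=\Phi(\gamma^{-1}x)$.

\begin{lem}\label{lem:equivariance}
We have $I(\gamma\Phi)=I(\Phi)-\Phi(0)\ln|\det\gamma|$.
\end{lem}

\begin{proof}
The element $\gamma$ acts on the tower by sending $(\varphi,\eta)$ to $(\varphi^{\gamma\hA^r},\eta_{\gamma\hA^r}\circ\gamma)$. This replaces $\eta_Y$ by $\eta_{\gamma Y}\circ\gamma$. By \eqref{eqn:stable}, it replaces $R_Y$ by $R_{\gamma Y}$. So it replaces $\lambda(\phi)$ by $\lambda(\gamma\phi)$.

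Choose a normal projective model over $A$, of sufficiently high level, which dominates the models in use and their translates by $\gamma$. A $\QQ$-line bundle on it is determined by the norms that it induces at divisorial valuations. So the pull-back of the model of $\Lcal(\phi)$ under $\gamma$ is the model of $\Lcal(\gamma\phi)$. By \eqref{eqn:stable}, the two preimages of the boundary coincide. Off the boundary we have $\gamma^*P=P+r^{-1}\ln|\det\gamma|$, and on it both sides are $-\infty$. Hence
\[
\gamma^*\Lcal(\phi)=\Lcal(\gamma\phi)+\frac{\phi(0)}{r}\ln|\det\gamma|.
\]
The lemma follows from the projection formula.
\end{proof}

\subsection{Invariant distributions}

The next lemma is a known uniqueness statement, which for $r=1$ underlies Weil's treatment of Tate's thesis \cite{Weil}. We include a short proof.

\begin{lem}\label{lem:unique}
Let $J$ be a linear form on $S(\Mat_r(\AA^\infty))$ with $J(\gamma\Phi)=J(\Phi)$ for all $\gamma\in\GL_r(\AA^\infty)$. Then $J(\Phi)=\Phi(0)\,J(\one_{\Mat_r(\hA)})$.
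\end{lem}

\begin{proof}
It suffices to prove the analogous statement over a local field $F$. Let $O$ be its ring of integers, $\varpi$ a uniformizer, and $q_F$ the size of the residue field.

Say that a coset $B=x+\Mat_r(O)$ has \emph{rank} $j$ if exactly $j$ elementary divisors of $x$ lie outside $O$. After scaling, $\Phi$ is a linear combination of characteristic functions of such cosets. So we must show that $J$ vanishes on cosets of positive rank. On functions supported in $\GL_r(F)$, the form $J$ is $c$ times a Haar measure, for some real $c$. Cosets of rank $r$ lie in $\GL_r(F)$.

Let $B$ have rank $j<r$. Translating by $\GL_r(O)$, we may assume that the rows of $x$ are $\varpi^{-n_1}e_1,\dots,\varpi^{-n_j}e_j,0,\dots,0$, where $n_i\ge1$ and $e_1,\dots,e_r$ is a basis of $O^r$. The translate $\mathrm{diag}(1,\dots,1,\varpi^{-1})B$ is a disjoint union of $q_F^r$ cosets, indexed by the last row in $\varpi^{-1}O^r/O^r$. For $q_F^j$ of them, that row lies in the span of $\varpi^{-1}e_1,\dots,\varpi^{-1}e_j$, and these cosets are translates of $B$. The others have rank $j+1$. Hence $(1-q_F^j)J(\one_B)$ is a non-empty sum of values of $J$ on cosets of rank $j+1$.

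By descending induction, $J(\one_B)$ is a positive multiple of $(-1)^{r-j}c$ for every coset $B$ of rank $j\ge1$. The relation for $j=0$ then forces $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z(s,\Phi):=\int_{\GL_r(\AA^\infty)}\Phi(x)|\det x|^sd^\times x$. By \cite[Theorem~3.3]{GJ}, the quotient $Z(s,\Phi)/Z_r(s)$ is a Laurent polynomial in $q^{-s}$. The function $Z_r$ is holomorphic and non-zero at $s=0$, and
\[
Z(s,\gamma\Phi)=|\det\gamma|^sZ(s,\Phi).
\]
So Lemma~\ref{lem:unique} gives $Z(0,\Phi)=\Phi(0)Z_r(0)$. Differentiating the displayed identity and using Lemma~\ref{lem:equivariance}, we see that
\[
J(\Phi):=I(\Phi)+\frac{Z'(0,\Phi)}{Z_r(0)}
\]
is invariant. By \eqref{eqn:volume}, its value on $\one_{\Mat_r(\hA)}$ is $-\sigma_r(Q)$. So Lemma~\ref{lem:unique} gives $J(\Phi)=-\Phi(0)\sigma_r(Q)$. Now take $\Phi=\one_{Y_1}\otimes\dots\otimes\one_{Y_r}$ and use \eqref{eqn:omegaY}.
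\end{proof}

\section{Heights of special subvarieties}\label{sec:special}

We keep the notation of Section~\ref{sec:app-intro}, and apply the preceding results with $\Ocal_K$ in place of $A$.

\subsection{The Colmez-type formula}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Let $\varphi$ be the universal Drinfeld $\Ocal_K$-module of rank $r$ at a sufficiently high level. The variety $\Zfk=\Zfk(K,Y)$ is the image of the map $\varphi\mapsto(\varphi^Y_a)_{a\in A}$. Choose a normal projective model of the source on which $\ho_Y$ is defined and which maps to $\oM_{nr}$. By \eqref{eqn:stable}, the pull-back of $\omega$ from $\oM_{nr}$ is the model of $\ho_Y$, and the two preimages of the boundary coincide. As $\omega$ is big on the source, the map to $\overline\Zfk$ is generically finite.

It remains to compare the metrics at infinity. By \eqref{eqn:RR}, an $A$-lattice $\Lambda$ of rank $m$ satisfies
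\[
\lim_{T\to\infty}\frac1T\int_0^T\Big(\ln\#\{\lambda\in\Lambda:|\lambda|\le e^v\}-mv\Big)dv=m\big(P(\Lambda)-\varepsilon_A\big).
\]
Apply this to an $\Ocal_K$-lattice of rank $r$, first as an $A$-lattice and then as an $\Ocal_K$-lattice. In the second case the normalized absolute value is $|\cdot|^n$. Writing $P_A$ and $P_K$ for the two Taguchi metrics, we get $n(P_A-\varepsilon_A)=P_K-\varepsilon_{\Ocal_K}$. By \eqref{eqn:disc}, we have $\varepsilon_{\Ocal_K}-n\varepsilon_A=\frac12\ln\dfk_K$. So the period lattice $\Lambda_Y$ of $\varphi^Y$ satisfies
\[
nP_A(\Lambda_Y)=P_K(\Lambda)+\frac1r\ln\vol(Y)-\frac12\ln\dfk_K .
\]
Thus, in the normalization of $K$, the pull-back of $\ho$ is $\ho_Y-\frac12\ln\dfk_K$. Viewing a $K$-variety as a $k$-variety multiplies geometric degrees by $n$, and leaves arithmetic intersection numbers unchanged. Theorem~\ref{thm:main} for $\Ocal_K$ now gives
\[
nr\,h(\Zfk)=-\frac{\zeta_Y'(0)}{\zeta_Y(0)}-\sigma_r(Q_K)-\frac r2\ln\dfk_K .\qedhere
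\]
\end{proof}

\subsection{Growth of the height}

For CM points with maximal order, the estimate of Corollary~\ref{cor:northcott} goes back to \cite{Wei20}, where it is derived from Ihara's bounds \cite{Iha}.

\begin{proof}[Proof of Corollary~\ref{cor:northcott}]
First let $Y=\widehat\Ocal_K^r$, so that $\zeta_Y(s)=\prod_{i=0}^{r-1}\zeta_{\Ocal_K}(s-i)$. Let $N_m$ be the number of points of the curve of $K$ over the field with $q_K^m$ elements. The functional equation gives, for $0\le i<r$,
\[
-\frac{\zeta_{\Ocal_K}'(-i)}{\zeta_{\Ocal_K}(-i)}=2g_K\ln q_K-\ln q_K\sum_{m\ge1}\frac{N_m-q_K^m-1}{q_K^{m(i+1)}}+O(1).
\]
The numerator is $O(q_K^m)$, because $[K:k]$ is bounded. By Weil's theorem, its absolute value is also at most $2g_Kq_K^{m/2}$. So the series is $O(\ln(g_K+2))$. Since $\ln\dfk_K=2g_K\ln q_K+O(1)$, the estimate follows from Theorem~\ref{thm:special}.

In general, translating $Y$ by $\GL_r(\AA_K^\infty)$ does not change $\Zfk(K,Y)$ or $\zeta_Y$. So we may assume that the largest $\widehat\Ocal_K$-submodule of $Y$ is $\widehat\Ocal_K^r$. Then $\vol(Y)=\cfk(Y)$. Choose an additive character for which $\widehat\Ocal_K$ is self-dual. The dual lattice $Y^\perp$ generates $\widehat\Ocal_K^r$ over $\widehat\Ocal_K$.

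For a prime $\pfk$ of $A$, of norm $q_\pfk$, let $\mathbf E_\pfk(Y)$ be the expected value of $\ln|\det(x_1,\dots,x_r)|$ for independent uniformly distributed $x_i\in Y_\pfk^\perp$. The local functional equation \cite[Theorem~3.3]{GJ} says that the zeta integral of $\Phi$ at $s$ equals that of its Fourier transform at $r-s$, once each is divided by the integral for the standard lattice. The Fourier transform of $\one_{Y_\pfk^r}$ is the density of the uniform distribution on $(Y_\pfk^\perp)^r$. Differentiating at $s=0$ gives
\[
-\frac{\zeta_Y'(0)}{\zeta_Y(0)}=-\sum_{i=0}^{r-1}\frac{\zeta_{\Ocal_K}'(-i)}{\zeta_{\Ocal_K}(-i)}+\ln\cfk(Y)+\sum_{\pfk\in\Sigma}\big(\mathbf E_\pfk(Y)-\mathbf E_\pfk(\widehat\Ocal_K^r)\big),
\]
where $\Sigma$ is the set of primes at which $Y$ is not standard.

We claim that
\[
-\frac{nr\ln q_\pfk}{q_\pfk-1}\le\mathbf E_\pfk(Y)\le0 .
\]
Let $w$ be a place of $K$ above $\pfk$, of local degree $n_w$. Fix linearly independent $x_1,\dots,x_{i-1}$ in $K_w^r$, and consider the seminorm
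\[
\Vert x\Vert':=\Vert x_1\wedge\dots\wedge x_{i-1}\wedge x\Vert_w\big/\Vert x_1\wedge\dots\wedge x_{i-1}\Vert_w ,
\]
where $\Vert\cdot\Vert_w$ is the sup norm. Its maximum on the standard lattice is one. Hence the same is true on $Y_\pfk^\perp$. For $j\ge1$, the elements with $\Vert x\Vert'<q_\pfk^{-n_w(j-1)}$ form an $A_\pfk$-submodule of $Y_\pfk^\perp$ whose quotient is not killed by $\pfk^{j-1}$. So this submodule has index at least $q_\pfk^j$. Therefore the expected value of $-\ln\Vert x_i\Vert'$ is at most $n_w\ln q_\pfk/(q_\pfk-1)$. Summing over $i$ and $w$ proves the claim.

The claim also applies to the standard lattice. As $\prod_{\pfk\in\Sigma}q_\pfk\le\cfk(Y)$, the sum over $\Sigma$ is $O(\ln\ln(3\cfk(Y)))$. This proves the estimate.

A bound on the height therefore bounds both $g_K$ and $\cfk(Y)$. There are only finitely many extensions $K/k$ of bounded degree and bounded genus. For each of them, only finitely many $\hA$-lattices contain $\widehat\Ocal_K^r$ with bounded index.
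\end{proof}

\end{document}
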